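\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bk}{\mathbf{k}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\area}{area}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Mass Equidistribution at the Planck Scale]{Mass Equidistribution at the Planck Scale Around Every Point of an Arithmetic Surface}
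\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the mass of Hecke--Maass forms in small balls with a prescribed centre, on the modular surface and on the compact surfaces attached to maximal quaternion orders. We show that over the forms with spectral parameter of size $T$, the normalized mass in a ball of radius $r$ has variance at most $(1+Tr)^{-1}(\log T)^{O(1)}$. Hence, around any given point, almost all forms equidistribute in all small balls of radius at least $T^{-1}(\log T)^{O(1)}$. For a prescribed centre, equidistribution was previously known down to radius $T^{-1/42+\epsilon}$ for almost all forms, and down to $T^{-1/3+\epsilon}$ under the generalized Lindel\"of hypothesis. The case $r=0$ gives an essentially optimal bound for the spectral fourth moment at every point. All of the results are unconditional.
\end{abstract}

\maketitle

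\section{Introduction}

Let $X=\Gamma\backslash\hh$ be the modular surface, or the compact surface attached to a maximal order in an indefinite quaternion division algebra over $\qq$. Let $\nu$ be the hyperbolic probability measure on $X$, and let $\phi$ be a Hecke--Maass form with Laplace eigenvalue $\frac14+t_\phi^2$, scaled so that $\int_X|\phi|^2d\nu=1$. If $B_r(w)\subset\hh$ is the ball of radius $r$ about $w$, we put
\[
M_\phi(w,r):=\frac{1}{\area B_r(w)}\int_{B_r(w)}|\phi(z)|^2\frac{dxdy}{y^2},\qquad M_\phi(w,0):=|\phi(w)|^2 .
\]
This depends only on the image of $w$ in $X$. By the quantum unique ergodicity theorems of Lindenstrauss \cite{Lin} and Soundararajan \cite{Sou}, $M_\phi(w,r)\to1$ as $t_\phi\to\infty$ when $r>0$ is fixed. Since $\phi$ oscillates with wavelength about $1/t_\phi$, nothing of this kind can be expected below the \emph{Planck scale} $r=1/t_\phi$. The random wave model of Berry \cite{Ber} and Hejhal--Rackner \cite{HR92} suggests that this is the only barrier; see \cite[\S1.3]{Hum}.

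\begin{conj}[Equidistribution Above the Planck Scale]\label{conj}
For each $w\in X$ and each $0<\delta<1$, we have $M_\phi(w,t_\phi^{-\delta})\to1$ as $t_\phi\to\infty$.
\end{conj}

Our aim is to prove the quantum ergodicity form of this conjecture: it holds at every point $w$ and for every $\delta<1$ once a set of forms of density zero is removed. We do so by estimating the variance
\[
\sum_{\phi\in\Fcal(T)}|M_\phi(w,r)-1|^2,\qquad \Fcal(T):=\{\phi:T<t_\phi\le 2T\},
\]
where $\phi$ runs over an orthonormal basis of Hecke--Maass forms. By Weyl's law, $\Fcal(T)$ has size of order $T^2$. The conjecture for the full sequence of forms remains open.

On a general compact manifold of negative curvature, Han \cite{Han} and Hezari--Rivi\`ere \cite{HR16} proved that almost all eigenfunctions equidistribute in balls whose radius is a small negative power of the logarithm of the eigenvalue. On the square two-dimensional torus, Lester and Rudnick \cite{LR} came within an arbitrarily small power of the Planck scale. On the modular surface, the mean square discrepancy bound of Luo and Sarnak \cite[Theorem 1.5]{LS} gives Conjecture \ref{conj} for almost all forms when $\delta<1/42$. For individual forms, Huang \cite{Hua} has recently treated balls that shrink at a logarithmic rate, and Young \cite[Proposition 1.5]{You} showed that the generalized Lindel\"of hypothesis gives the range $\delta<1/3$.

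The full range $\delta<1$ has been reached by averaging over the centre. Humphries \cite{Hum} showed under the generalized Lindel\"of hypothesis that each form equidistributes around all $w$ outside a set of small measure, and Humphries and Khan \cite{HK} proved this unconditionally for dihedral forms. These arguments expand $|\phi|^2$ spectrally and apply Parseval's identity in $w$, so they give no information about a point chosen in advance. At such a point, one would need cancellation among the signs of the triple product periods to pass $\delta=1/3$ by that route.

The case $r=0$ of the variance is the problem of bounding the fourth moment $\sum_{\phi}|\phi(w)|^4$. Steiner \cite{Ste}, Khayutin--Steiner \cite{KS} and Khayutin--Nelson--Steiner \cite{KNS} bounded moments of this type by the $L^2$-norm of a theta kernel. For hyperbolic surfaces they obtained sharp results in the weight and level aspects, but the bounds of \cite{KNS} depend exponentially on the spectral parameter of a Maass form. Theta kernels also underlie Nelson's work \cite{Nel} on the quantum variance of fixed observables. In the spectral aspect, Assing and Humphries \cite{AH} recently proved an essentially optimal fourth moment bound when $w$ is a Heegner point.

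In this paper we expand $\phi$ in polar coordinates about $w$. This writes $M_\phi(w,r)$ as an average of the squares of about $Tr$ Fourier coefficients, and Theorem \ref{thm:types} shows that sums of these squares exhibit square-root cancellation on average. From \cite{KS,KNS} we take the plan of subtracting the theta kernels at two points, integrating over a Siegel domain, and counting pairs of quaternions of equal norm according to whether their traces agree. The new ingredient is the test function, which is a superposition of Gaussians centred on a circle of radius about $T$. Summing over $Tr$ Fourier coefficients confines the Gaussians to arcs of angle about $1/(Tr)$, and the saving then comes from counting alone. A divisor sum estimate that is uniform in $w$ keeps all losses logarithmic.

We write $f\ll g$ or $f=O(g)$ when $|f|$ is at most a constant multiple of $g$, and $f\asymp g$ when $f\ll g\ll f$. Implied constants may depend on $X$ and on any subscripts. The letter $C$ denotes an absolute constant which may change from line to line. We put $\Lcal=\log T$ and $e(x)=e^{2\pi ix}$.

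\subsection{Quaternion Orders, Maass Forms, and Rankin--Selberg Convolutions}

Fix an indefinite quaternion algebra over $\qq$ of reduced discriminant $D$, embedded in $M_2(\rr)$, and a maximal order $\Ocal$ in it. When $D=1$ we take $\Ocal=M_2(\zz)$. Let $\Ocal(m)$ be the set of elements of determinant $m$, and put $\Gamma=\Ocal(1)$ and $G=\SL_2(\rr)$. We normalize Haar measure so that $\Gamma\backslash G$ has volume one, and we write
\[
\bn(u)=\begin{pmatrix}1&u\\0&1\end{pmatrix},\qquad
\ba(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},\qquad
\bk(\theta)=\begin{pmatrix}\cos\theta&\sin\theta\\-\sin\theta&\cos\theta\end{pmatrix}.
\]
The height of a point is $H(w)=1$ if $D>1$, and $H(w)=\max(1,\max_{\gamma\in\Gamma}\operatorname{Im}\gamma w)$ if $D=1$. For $g\in G$ we put $H(g)=H(gi)$.

For $m\geq 1$ coprime to $D$, the Hecke operator is
\[
T_mf(g)=m^{-1/2}\sum_{\gamma\in\Gamma\backslash\Ocal(m)}f(m^{-1/2}\gamma g).
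\]
The space $L^2(\Gamma\backslash G)$ decomposes into irreducible representations $\pi$ of $G$ on which the $T_m$ act by real scalars $\lambda_\pi(m)$. These are the trivial representation, the representations generated by Hecke--Maass forms and by holomorphic or antiholomorphic Hecke forms, and, when $D=1$, the unitary Eisenstein series. By a Hecke--Maass form we always mean a nonconstant square-integrable one. We write $\int d\pi$ for the sum and integral over this decomposition, and $\|\pi\|$ for one plus the absolute value of the Casimir eigenvalue.

Let $e_{\pi,n}$ be a unit vector of $\pi$ with $e_{\pi,n}(g\bk(\theta))=e^{2in\theta}e_{\pi,n}(g)$, and put $e_{\pi,n}=0$ if there is none. When $\pi=\pi_\phi$ is generated by a Hecke--Maass form $\phi$, all $n\in\zz$ occur. We then write $\phi_n=e_{\pi,n}$, with $\phi_0(g)=\phi(gi)$.

The Jacquet--Langlands correspondence and multiplicity one \cite{JL} allow us to use Rankin--Selberg theory for newforms of level $D$ (see \cite[Chapter 5]{IK}). As $D$ is squarefree and the central character is trivial, no dihedral forms occur, so the lower bound of Goldfeld, Hoffstein and Lieman \cite{GHL} applies. We need these facts in the following form.

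\begin{lemma}\label{lem:RS}
Let $\phi\in\Fcal(T)$ with $T\geq 2$, and let $\pi$ be nontrivial. The series $\sum_{(m,D)=1}\lambda_\pi(m)\lambda_\phi(m)m^{-s}$ continues holomorphically to $\operatorname{Re}s\ge3/4$, except for a simple pole at $s=1$ when $\pi=\pi_\phi$. In this half-plane it is $O_\phi((\|\pi\|+|s|)^C)$ for $|s-1|\ge1/4$. The residue $\kappa_\phi$ at the pole satisfies $\kappa_\phi\asymp L(1,\sym^2\phi)\gg1/\log T$.
\end{lemma}

\subsection{Statements of the Main Theorems}

\begin{thm}\label{thm:main}
There is an absolute constant $A\ge1$ such that, for every $T\ge2$ and every $w\in X$ with $H(w)\le T^3$,
\[
\sum_{\phi\in\Fcal(T)}\ \sup_{0\le r\le1/4}\,(1+Tr)\,\bigl|M_\phi(w,r)-1\bigr|^2\ll H(w)^2\,T^2(\log T)^A .
\]
\end{thm}

\begin{remark}
The random wave model predicts that $M_\phi(w,r)$ has variance of order $(1+Tr)^{-1}$. The theorem gives this as an upper bound, up to logarithms, for all radii at once. For fixed $r$ it has the strength of the bound $O(T^{1+\epsilon})$ that Luo and Sarnak \cite{LS} proved for smooth observables on the modular surface.
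\end{remark}

We say that a statement holds for \emph{almost all} forms if it fails for $o(T^2)$ members of $\Fcal(T)$ as $T\to\infty$.

\begin{cor}[Quantum Ergodicity at the Planck Scale]\label{cor:planck}
Let $w$ be any point of $X$. Then almost all $\phi$ satisfy
\[
|M_\phi(w,r)-1|\le\frac{(\log t_\phi)^A}{\sqrt{t_\phi r}}\qquad\text{for all }0<r\le\tfrac14 .
\]
In particular, along this sequence of density one, $M_\phi(w,r)\to1$ uniformly for $t_\phi^{-1}(\log t_\phi)^{2A+1}\le r\le 1/4$.
\end{cor}

\begin{remark}
Some forms have to be removed at this scale. Humphries \cite[Theorem 1.14]{Hum} showed that at any Heegner point of the modular surface, and for any $B>0$, equidistribution in balls of radius $t_\phi^{-1}(\log t_\phi)^B$ fails along a subsequence.
\end{remark}

Taking $r=0$ gives a fourth moment bound at every point, Heegner or not. By the local Weyl law and Cauchy--Schwarz, it is optimal up to the power of the logarithm.

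\begin{cor}[Spectral Fourth Moment]\label{cor:fourth}
Uniformly for $w$ in a fixed compact subset of $X$, we have
\[
\sum_{\phi\in\Fcal(T)}|\phi(w)|^4\ll T^2(\log T)^A .
\]
\end{cor}

The uniformity in $w$ also lets us treat many centres at once, as well as sets other than balls.

\begin{cor}\label{cor:many}
Let $0\le s\le2$, and let $\mathcal Z\subset X$ be a compact set that can be covered by $O(\varrho^{-s})$ balls of radius $\varrho$ for each $0<\varrho\le1$. Then almost all $\phi$ satisfy $M_\phi(w,r)=1+O_{\mathcal Z}(1/\log t_\phi)$ simultaneously for all $w\in \mathcal Z$ and all $r$ with $t_\phi^{-1/(1+s)}(\log t_\phi)^{A+5}\le r\le1/8$.
\end{cor}

For $s=2$ this reaches Young's exponent $1/3$ unconditionally, for almost all forms and all centres in a compact set. For $s=1$ it gives the exponent $1/2$ for all centres on a given smooth arc.

\begin{cor}\label{cor:sets}
For each $T$, let $\Omega_T$ be a set of positive measure in a fixed compact subset of $X$, and put $r=T^{-1}(\log T)^{A+1}$. Let $\Omega_T^+$ be the set of points within distance $r$ of $\Omega_T$, and let $\Omega_T^-$ be the set of points at distance more than $r$ from its complement. If $\nu(\Omega_T^+\setminus\Omega_T^-)=o(\nu(\Omega_T))$, then
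\[
\int_{\Omega_T}|\phi|^2d\nu=(1+o(1))\,\nu(\Omega_T)
\]
for all but $o(T^2)$ forms $\phi\in\Fcal(T)$.
\end{cor}

All of these results rest on the following square-root cancellation estimate.

\begin{thm}\label{thm:types}
Let $T\ge2$, and let $g,g'\in G$ have height at most $H$, where $1\le H\le T^3$. For every interval of integers $I\subset[-10T,10T]$,
\[
\sum_{\phi\in\Fcal(T)}\ \max_{I'\subset I}\ \Bigl|\sum_{n\in I'}\bigl(|\phi_n(g)|^2-|\phi_n(g')|^2\bigr)\Bigr|^2\ll H^2T^2|I|\,\Lcal^{C},
\]
where the maximum is over subintervals and $|I|$ is the number of elements of $I$.
\end{thm}

\subsection{Outline of the Paper}

Section \ref{sec:types} contains the proof of Theorem \ref{thm:types}. In Section \ref{sub:theta} we construct a theta kernel and bound a weighted form of our sum by its $L^2$-norm. In Section \ref{sub:siegel} we reduce the estimation of that norm to a counting problem, whose diagonal and off-diagonal parts are treated in Sections \ref{sub:diag} and \ref{sub:off}. We remove the weights in Section \ref{sub:finish}. In Section \ref{sec:balls} we deduce Theorem \ref{thm:main} and its corollaries. Two archimedean estimates are proved in Appendix \ref{app}. Statements called lemmas are quoted from the literature, and statements called propositions are proved here. Both theorems are trivial for bounded $T$, so we assume throughout that $T$ is large.

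\section{Cancellation in Sums of Squared Fourier Coefficients}\label{sec:types}

In this section $T,g,g',H$ and $I$ are as in Theorem \ref{thm:types}. We put
\[
d_\pi(n)=|e_{\pi,n}(g)|^2-|e_{\pi,n}(g')|^2,
\]
and we abbreviate a subscript $\pi_\phi$ to $\phi$. Note that $d_\pi=0$ when $\pi$ is trivial.

\subsection{The Theta Kernel and Reduction Using Rankin--Selberg Theory}\label{sub:theta}

We use the coordinates
\[
x=\begin{pmatrix}\alpha_0+\beta_0&\alpha_1+\beta_1\\-\alpha_1+\beta_1&\alpha_0-\beta_0\end{pmatrix},\qquad\beta=(\beta_0^2+\beta_1^2)^{1/2}
\]
on $M_2(\rr)$, so that $\det x=\alpha_0^2+\alpha_1^2-\beta^2$. The norm $|x|=(\alpha_0^2+\alpha_1^2+\beta^2)^{1/2}$ is invariant under multiplication by $\bk(\theta)$ on either side. We identify real numbers with scalar matrices, and we put $E(x)=e^{-2\pi|x|^2}$. The bilinear form $\langle x,x'\rangle=\det(x+x')-\det x-\det x'$ is integral on $\Ocal$, and the dual lattice $\Ocal^*$ satisfies $D\Ocal^*\subset\Ocal$.

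We need the following properties of the Weil representation; see \cite[\S1]{Shi} and \cite[Chapter 4]{Fol}.

\begin{lemma}\label{lem:weil}
There is a representation $\omega$ of $G$ on the Schwartz space of $M_2(\rr)$ which commutes with the substitutions $x\mapsto h^{-1}xh$ for $h\in G$, and which satisfies
\[
\omega(\bn(u)\ba(y))\Psi(x)=y\,e(u\det x)\Psi(\sqrt y\,x),\qquad
\bigl|\omega(\bk(\theta))E(\,\cdot-z)\bigr|(x)=E(x-z\cos\theta)
\]
for all $z\in M_2(\rr)$. For each Schwartz function $\Psi$, the function
\[
\Ncal(h)=\sum_{\mu\in\Ocal^*/\Ocal}\Bigl|\sum_{\gamma\in\Ocal+\mu}\omega(h)\Psi(\gamma)\Bigr|^2
\]
is continuous and left invariant under $\SL_2(\zz)$.
\end{lemma}

The second formula holds because $\omega(\bk(\theta))$ fixes $E$ and conjugates translation by $z$ into translation by $z\cos\theta$ followed by a modulation.

Let $S=c_1T$, where $c_1$ is a large constant fixed in Proposition \ref{prop:chi} below. Our test function is $\Psi(x)=\Phi(g^{-1}xg)-\Phi(g'^{-1}xg')$, where
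\[
\Phi(x)=\frac1{2\pi}\int_0^{2\pi}\eta(\vartheta)E\bigl(x-S\bk(\vartheta)\bigr)d\vartheta,\qquad\eta(\vartheta)=\sum_{n\in I}e^{-2in\vartheta}.
\]
Since $\omega$ commutes with conjugation, every $\omega(h)\Psi$ vanishes on scalar matrices. In particular $\gamma=0$ contributes nothing, so $\Ncal$ tends to zero in the cusp. We write $\int\Ncal$ for its mean value on $\SL_2(\zz)\backslash G$.

For $\xi>0$ and $h\in G$, put $f_\xi(h)=E(\sqrt\xi\,h-S)$. This function is invariant under conjugation by $\bk(\theta)$. The operator $\pi(f_\xi)=\int_Gf_\xi(h)\pi(h)dh$ therefore preserves the line spanned by $e_{\pi,n}$, and we may write
\[
\pi(f_\xi)e_{\pi,n}=\|f_\xi\|_1\,\chi_\pi(n,\xi)\,e_{\pi,n}.
\]
Let $J=[(S-1)^2,(S+1)^2]$. The following is proved in Appendix \ref{app}.

\begin{prop}\label{prop:chi}
If $c_1$ is large enough, then for $\xi\in J$, $\phi\in\Fcal(T)$ and $|n|\le10T$ we have
\[
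\|f_\xi\|_1\asymp T^{-3},\qquad|\chi_\phi(n,\xi)-1|\le\tfrac12,\qquad\chi_\phi(n+1,\xi)-\chi_\phi(n,\xi)\ll T^{-1}.
\]
\end{prop}

\begin{prop}\label{prop:spectral}
We have
\[
\sum_{\phi\in\Fcal(T)}\frac1{|J|}\int_J\Bigl|\sum_{n\in I}\chi_\phi(n,\xi)d_\phi(n)\Bigr|^2d\xi\ll T^3\Lcal\int\Ncal .
\]
\end{prop}

\begin{proof}
For $h\in G$, let
\[
F_\xi(h)=\Phi(\sqrt\xi\,h)=\frac1{2\pi}\int_0^{2\pi}\eta(\vartheta)f_\xi(h\bk(-\vartheta))d\vartheta .
\]
Then $\pi(F_\xi)$ is the projection onto the vectors $e_{\pi,n}$ with $n\in I$, followed by $\pi(f_\xi)$. Let $(m,D)=1$. The composite of $T_m$ with the action of $F_\xi$ on $L^2(\Gamma\backslash G)$ has kernel $m^{-1/2}\sum_{\gamma\in\Ocal(m)}F_\xi(m^{-1/2}g_1^{-1}\gamma g_2)$. We take $\xi=my$, expand this kernel spectrally at $(g,g)$ and at $(g',g')$, and subtract. This gives
\[
\sum_{\gamma\in\Ocal(m)}\Psi(\sqrt y\,\gamma)=\sqrt m\,Q_y(m),\qquad Q_y(m):=\int\lambda_\pi(m)c_\pi(my)\,d\pi,
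\]
where $c_\pi(\xi)=\|f_\xi\|_1\sum_{n\in I}\chi_\pi(n,\xi)d_\pi(n)$. By applying powers of the Casimir operator to $f_\xi$, we see that $\chi_\pi(n,\xi)$ and its derivatives in $\xi$ decay faster than any power of $\|\pi\|$, locally uniformly in $\xi$. Moreover, for fixed $n$ and $g$, the integral $\int\|\pi\|^{-k}|e_{\pi,n}(g)|^2d\pi$ is finite for large $k$. So the expansion converges rapidly.

Choose $\psi\in C_c^\infty(0,\infty)$ with $0\le\psi(\xi)\le\xi$ everywhere and $\psi(\xi)=\xi$ on $J$. On sequences, consider the semidefinite inner product
\[
(Q,Q')_y=y\sum_{(m,D)=1}\psi(my)Q(m)\overline{Q'(m)} .
\]
Let $Q_y'$ be the part of $Q_y$ coming from the $\pi_\phi$ with $\phi\in\Fcal(T)$. We keep only the term $\mu=0$ of $\Ncal$ and apply Parseval's identity in $u$, obtaining
\begin{equation}\label{eq:horo}
\int_0^1\Ncal(\bn(u)\ba(y))du\ \ge\ (Q_y,Q_y)_y\ \ge\ 2\operatorname{Re}(Q_y,Q_y')_y-(Q_y',Q_y')_y .
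\end{equation}

We now let $y\to0$ with everything else fixed. By Mellin inversion and Lemma \ref{lem:RS}, moving the contour to $\operatorname{Re}s=3/4$,
\[
y\sum_{(m,D)=1}\lambda_\pi(m)\lambda_\phi(m)\,(\psi c_\pi\overline{c_\phi})(my)=\mathbf 1_{\pi=\pi_\phi}\,\kappa_\phi\int_0^\infty\psi|c_\phi|^2d\xi+O\Bigl(y^{1/4}\|\pi\|^{-k}\sum_{n\in I}|d_\pi(n)|\Bigr)
\]
for every $k$, with an implied constant independent of $y$ and $\pi$. The error is integrable over $\pi$. Hence both inner products on the right of \eqref{eq:horo} tend to $\sum_\phi\kappa_\phi\int\psi|c_\phi|^2d\xi$. The left side tends to $\int\Ncal$, by the equidistribution of long closed horocycles \cite{Sar}. We conclude that
\[
\sum_{\phi\in\Fcal(T)}\kappa_\phi\int_J|c_\phi(\xi)|^2\xi\,d\xi\le\int\Ncal .
\]
The proposition follows, since $\kappa_\phi\gg1/\Lcal$, $|J|\asymp T$, and $\xi\|f_\xi\|_1^2\asymp T^{-4}$ on $J$.
\end{proof}

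\subsection{Breaking Up the Siegel Domain}\label{sub:siegel}

Our next goal is the following upper bound.

\begin{prop}\label{prop:geom}
We have $\int\Ncal\ll H^2|I|\,T^{-1}\Lcal^C$.
\end{prop}

We deduce it from a counting statement, whose proof occupies the next two subsections. Let $\Ocal^0$ be the set of elements of $\Ocal$ of trace zero, and put
\[
\Lambda=g^{-1}\Ocal^0g,\qquad\Ccal(V,\varrho)=\{v\in M_2(\rr):\alpha_0(v)=0,\ |\alpha_1(v)|\le V,\ \beta(v)\le\varrho\}.
\]
Let $\Pcal(U,V,\varrho)$ be the number of solutions of
\begin{equation}\label{eq:count}
a^2+\det v=a'^2+\det v'
\end{equation}
in integers $|a|,|a'|\le U$ and nonzero vectors $v,v'\in\Lambda\cap\Ccal(V,\varrho)$.

\begin{prop}\label{prop:count}
For $U\ge V\ge\varrho>0$, we have $\Pcal(U,V,\varrho)\ll H^2UV(1+\varrho)^5\log^C(2+V)$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:geom}]
Put $\sigma=S|\cos\theta|$. Since $\eta$ has period $\pi$, Lemma \ref{lem:weil} gives
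\[
|\omega(\ba(y)\bk(\theta))\Phi(x)|\le y\,W(\sqrt y\,x,\sigma),\qquad W(x,\sigma):=\int_0^{2\pi}|\eta(\vartheta)|E(x-\sigma\bk(\vartheta))d\vartheta .
\]
We cover a fundamental domain by the elements $\bn(u)\ba(y)\bk(\theta)$ with $0\le u\le1$ and $y\ge1/2$. Haar measure is a multiple of $y^{-2}du\,dy\,d\theta$. On a coset of $\Ocal$ in $\Ocal^*$ the determinant is constant modulo $1$, so we may apply Parseval's identity in $u$. As scalar $\gamma$ do not contribute, $\int\Ncal$ is bounded by a constant times the sum of
\[
\mathcal I[W]:=\int_{1/2}^\infty\int_0^S\sum_{m\in\qq}\Bigl(\sum_{\substack{x\in g^{-1}\Ocal^*g,\ x\notin\rr\\\det x=m}}W(\sqrt y\,x,\sigma)\Bigr)^2\frac{d\sigma}{\sqrt{S^2-\sigma^2}}\,dy
\]
and the same expression for $g'$. It suffices to treat $g$. On nonnegative functions, $\mathcal I[\,\cdot\,]^{1/2}$ is increasing and subadditive.

We have $|\eta(\vartheta)|\le\min(|I|,|\sin\vartheta|^{-1})$, and so $W\ll\sum_\ell W_\ell$. Here $\ell$ runs over the powers of $2$ in $[\frac1{2|I|},1]$, and
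\[
W_\ell(x,\sigma)=\frac1\ell\int_{|\sin\vartheta|\le\ell}E(x-\sigma\bk(\vartheta))d\vartheta .
\]
The range of integration has measure $O(\ell)$, and the integral over all $\vartheta\in[0,2\pi]$ is $O(1/\sigma)$. Let $\mathcal R(\sigma,\ell)$ be the set of points within distance $\Lcal$ of $\{\sigma\bk(\vartheta):|\sin\vartheta|\le\ell\}$. Then
\begin{equation}\label{eq:W}
W_\ell(x,\sigma)\ll\frac{\mathbf 1_{\mathcal R(\sigma,\ell)}(x)}{1+\sigma\ell}+e^{-\pi\Lcal^2}e^{-\pi\max(0,|x|-S)^2}.
\end{equation}

For $\gamma\in\Ocal$ we have $2\gamma-\operatorname{tr}\gamma\in\Ocal^0$. Thus each $x$ occurring in $\mathcal I$ satisfies
\begin{equation}\label{eq:split}
2Dx=a+v,\qquad a\in\zz,\quad0\ne v\in\Lambda .
\end{equation}
By Proposition \ref{prop:lattice}(1) below, the points of $g^{-1}\Ocal^*g$ are separated by $\gg T^{-3}$. The second term of \eqref{eq:W} is $O(e^{-\pi\Lcal^2}S^5|x|^{-5})$, so its sum over all the points $\sqrt y\,x$ is $O(e^{-\pi\Lcal^2}T^{20}y^{-5/2})$. Its contribution to $\mathcal I$ is therefore $O(T^{-10})$.

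In the first term of \eqref{eq:W}, only $y\ll T^8$ can contribute. We split the integral into $O(\Lcal^2)$ boxes
\[
Y\le y\le2Y,\qquad Z\le\sigma+2\Lcal\le2Z,\qquad\text{where }Y\ge\tfrac12,\quad 2\Lcal\le Z\ll T.
\]
On such a box, $1+\sigma\ell\gg(\Lcal+Z\ell)/\Lcal$. Also, $\sqrt y\,x\in\mathcal R(\sigma,\ell)$ implies that $\bigl|\sqrt y\,|x|-\sigma\bigr|\le\Lcal$ and that
\begin{equation}\label{eq:box}
|\alpha_0(x)|\le\frac{3Z}{\sqrt Y},\qquad|\alpha_1(x)|\le\frac{2Z\ell+\Lcal}{\sqrt Y},\qquad\beta(x)\le\frac{\Lcal}{\sqrt Y}.
\end{equation}
For fixed $x$ and $\sigma$, the inequality $\bigl|\sqrt y\,|x|-\sigma\bigr|\le\Lcal$ confines $y\in[Y,2Y]$ to a set of measure $O(Y\Lcal/Z)$. This is trivial if $Z\le8\Lcal$, and otherwise it holds because $\sigma\ge3Z/4\geq 6\Lcal$. The set $\sigma\le2Z$ has measure $O(Z/S)$ for $d\sigma/\sqrt{S^2-\sigma^2}$. So after opening the square, each pair $(x,x')$ is counted on a part of the box of measure $O(Y\Lcal/T)$.

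By \eqref{eq:split}, the number of pairs is at most $\Pcal(U,V,\varrho)$, where $U,V,\varrho$ are $2D$ times the three bounds in \eqref{eq:box}. We have $\varrho\le V\le U\ll T$ and $\varrho\ll\Lcal$. By Proposition \ref{prop:count}, the box contributes
\[
\ll\frac{\Lcal^2}{(\Lcal+Z\ell)^2}\cdot\frac{Y\Lcal}{T}\cdot\frac{H^2Z(\Lcal+Z\ell)\Lcal^C}{Y}\ll\frac{H^2\Lcal^C}{T\ell}\ll\frac{H^2|I|\Lcal^C}{T}.
\]
Summing over the boxes and over $\ell$ completes the proof.
\end{proof}

\subsection{Diagonal Contribution}\label{sub:diag}

We first record how the lattice $\Lambda$ depends on $g$. Its covolume is independent of $g$.

\begin{prop}\label{prop:lattice}
The lattice $\Lambda$ has the following properties.
\begin{enumerate}
\item Every nonzero vector has length $\gg1/H$.
\item For $\varrho\le2$, there are $O(H\varrho)$ nonzero vectors of length at most $\varrho$.
\item For $\varrho\ge1$, every ball of radius $\varrho$ contains $O(H\varrho^3)$ vectors.
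\item For $V\ge\varrho\ge1$, the cylinder $\Ccal(V,\varrho)$ contains $O((V+H)\varrho^2)$ vectors.
\end{enumerate}
\end{prop}

\begin{proof}
The statements are unchanged if $g$ is replaced by $\gamma g\bk(\theta)$ with $\gamma\in\Gamma$. If $D>1$, we may therefore take $g$ in a fixed compact set. The points of $\Lambda$ are then separated by $\gg1$, and all four claims follow by packing.

If $D=1$, we may take $g=\bn(u)\ba(y)$ with $1/2\le y\le H$. The vectors of $\Lambda$ are
\[
\begin{pmatrix}j_2-uj_1&(j_3+2uj_2-u^2j_1)/y\\j_1y&uj_1-j_2\end{pmatrix},\qquad j_1,j_2,j_3\in\zz .
\]
Looking at the first nonzero $j_i$ gives (1). Choosing $j_1,j_2,j_3$ in turn shows that a ball of radius $\varrho$ contains $O((1+\varrho)^2(1+\varrho H))$ vectors. This gives (3), and together with (1) it gives (2). In the cylinder there are $O(1+V/y)$ choices for $j_1$. The bound on $\beta_0$ then leaves $O(\varrho)$ choices for $j_2$, and the bound on $\beta_1$ leaves $O(\varrho y)$ choices for $j_3$. This gives (4).
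\end{proof}

If $V\le1$, then by (2) there are $O(H^2V^2)$ pairs $(v,v')$ in \eqref{eq:count}, each with $O(1+U)$ pairs $(a,a')$. Since $(1+U)V\le2U$, Proposition \ref{prop:count} holds in this case. From now on we assume that $V>1$. After increasing $\varrho$ if necessary, we may also assume that $\varrho\ge1$. We write $\Pcal=\Pcal^{diag}+\Pcal^{OD}$, where $\Pcal^{diag}$ counts the solutions with $a'=\pm a$.

\begin{prop}\label{prop:diag}
We have $\Pcal^{diag}\ll H^2UV\varrho^5$.
\end{prop}

\begin{proof}
There are $O(U)$ choices for $(a,a')$, and by (4) there are $O(HV\varrho^2)$ choices for $v$. The equation $\det v=\det v'$ gives $|\alpha_1(v')^2-\alpha_1(v)^2|\le\varrho^2$, so $|\alpha_1(v')|$ is within $\varrho$ of $|\alpha_1(v)|$. Thus $v'$ lies in one of two balls of radius $2\varrho$, and (3) leaves $O(H\varrho^3)$ choices.
\end{proof}

\subsection{Off-Diagonal Contribution}\label{sub:off}

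For a nonzero integer vector $\mathbf z$, let $\tau(\mathbf z)$ be the number of positive integers dividing all of its entries, and put $\tau(\mathbf 0)=0$. For a polynomial with integer coefficients, we apply $\tau$ to its vector of coefficients.

In the off-diagonal case we have $2(a'-a)(a'+a)=\langle v+v',v-v'\rangle\ne0$. Hence
\begin{equation}\label{eq:OD}
\Pcal^{OD}\ll\sum_{x,x'\in\Lambda\cap\Ccal(2V,2\varrho)}\tau(\langle x,x'\rangle).
\end{equation}
The pointwise divisor bound would cost a factor $T^\epsilon$ here. To lose only logarithms, we average using an inequality of Landreau \cite{Lan} and the standard theory of reduced bases (see \cite[Chapter 12]{Dav}).

\begin{lemma}\label{lem:landreau}
For every integer $m\ge1$, we have $\tau(m)\ll\sum_{q\mid m,\ q\le m^{1/6}}\tau(q)^C$.
\end{lemma}

\begin{lemma}\label{lem:basis}
Let $\lambda_1\le\lambda_2\le\lambda_3$ be the successive minima of $\Lambda$ with respect to $\Ccal=\Ccal(V,\varrho)$. Then $\lambda_1\lambda_2\lambda_3\asymp(V\varrho^2)^{-1}$ and $\#(\Lambda\cap\Ccal)\asymp\prod_i(1+\lambda_i^{-1})$. There is a basis $v_1,v_2,v_3$ of $\Lambda$ with $v_i\in O(\lambda_i)\,\Ccal$, such that $n_i\ll\lambda_i^{-1}$ whenever $\sum n_iv_i\in\Ccal$.
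\end{lemma}

\begin{prop}\label{prop:content}
Let $\mathbf u,\mathbf z$ be integer vectors of the same length, and let $N\ge2$. Suppose that the entries of $n\mathbf u+\mathbf z$ have greatest common divisor $O(N^6)$ for every integer $|n|\le N$. Then
\[
\sum_{|n|\le N}\tau(n\mathbf u+\mathbf z)\ll\tau(\mathbf u,\mathbf z)\,N(\log N)^C .
\]
\end{prop}

\begin{proof}
We may assume that $(\mathbf u,\mathbf z)\ne\mathbf 0$. Since $\tau(mm')\le\tau(m)\tau(m')$, we may also assume that this vector is primitive. If $q$ divides both $n\mathbf u+\mathbf z$ and $n'\mathbf u+\mathbf z$, then it divides $(n-n')\mathbf u$ and $(n-n')\mathbf z$, and hence it divides $n-n'$. By Lemma \ref{lem:landreau}, the sum is therefore $\ll\sum_{q\ll N}\tau(q)^CN/q\ll N(\log N)^C$.
\end{proof}

\begin{prop}\label{prop:divisor}
For $V\ge\varrho\ge1$, we have
\[
\sum_{x,x'\in\Lambda\cap\Ccal(V,\varrho)}\tau(\langle x,x'\rangle)\ll H^2V^2\varrho^5\log^C(2+V).
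\]
\end{prop}

\begin{proof}
Let $c_2\geq 1$ be a large constant, and suppose first that $V\le(c_2H\varrho)^3$. Since $\langle x,x'\rangle\ll V^2$, each term is $\ll V^{1/3}\ll\min(V,H\varrho)$. By Proposition \ref{prop:lattice}(4), the sum is
\[
\ll(V^2+H^2)\varrho^4\min(V,H\varrho)\ll H^2V^2\varrho^5 .
\]

Now suppose that $V>(c_2H\varrho)^3$, and apply Lemma \ref{lem:basis}. As $V\ge H$, Proposition \ref{prop:lattice}(4) gives $\prod(1+\lambda_i^{-1})\ll\prod\lambda_i^{-1}$, and so $\lambda_3\ll1$. We can therefore choose $N_1\ge N_2\ge N_3\ge2$ with $N_i\asymp\lambda_i^{-1}$ such that the box $\{\sum n_iv_i:|n_i|\le N_i\}$ contains $\Lambda\cap\Ccal$. This box lies in $O(1)\,\Ccal$, and
\[
N_1N_2N_3\asymp V\varrho^2,\qquad N_1\gg V^{1/3}.
\]
Put $b_{ij}=\langle v_i,v_j\rangle$. We claim that
\begin{equation}\label{eq:b11}
0<|b_{11}|\ll N_2^4 .
\end{equation}
The upper bound follows from $|v_1|\ll V/N_1\ll N_2^2$. If $b_{11}=0$, then $|\alpha_1(v_1)|=\beta(v_1)$, and so $|v_1|\ll\varrho/N_1\ll1/(c_2H)$. The implied constant does not depend on $c_2$, so this contradicts Proposition \ref{prop:lattice}(1) once $c_2$ is large.

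It remains to sum $\tau(B)$ over $|m_i|,|n_i|\le N_i$, where $B=\sum_{i,j}b_{ij}m_in_j$. We apply Proposition \ref{prop:content} to the variables $m_1,n_1,m_2,n_2$, in this order. Before each step, the summand is $\tau$ of $B$ regarded as a polynomial in the variables already summed, with the other variables fixed. The coefficient vector of this polynomial is an affine function of the next variable, as the proposition requires.

In the first two steps, all of the coefficients are $O(V^2)=O(N_1^6)$. In the last two steps, one of the coefficients is $b_{11}$, so their greatest common divisor is $O(N_2^4)$ by \eqref{eq:b11}. Thus the hypothesis holds each time.

After the fourth step, the coefficients include $b_{11}$, $b_{12}$ and $b_{22}$. Any common divisor of these three divides $\det(b_{ij})$, which is a nonzero integer depending only on $\Ocal$. The remaining summand is therefore $O(1)$. Summing over $m_3$ and $n_3$ gives the bound
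\[
(N_1N_2N_3)^2(\log N_1)^C\ll V^2\varrho^4\log^C(2+V).\qedhere
\]
\end{proof}

Since $V\le U$, Proposition \ref{prop:count} follows from \eqref{eq:OD} and Propositions \ref{prop:diag} and \ref{prop:divisor}.

\subsection{Proof of Theorem \ref{thm:types}}\label{sub:finish}

Propositions \ref{prop:spectral} and \ref{prop:geom} apply to every interval $I'\subset I$, and they give
\begin{equation}\label{eq:weighted}
\sum_{\phi\in\Fcal(T)}\frac1{|J|}\int_J\Bigl|\sum_{n\in I'}\chi_\phi(n,\xi)d_\phi(n)\Bigr|^2d\xi\ll H^2T^2|I'|\Lcal^C .
\end{equation}
We insert the maximum by the Rademacher--Menshov argument. Each subinterval of $I$ is a disjoint union of $O(\Lcal)$ dyadic intervals $\zz\cap[2^jk,2^j(k+1))$ contained in $I$. The sizes of all the dyadic intervals contained in $I$ add up to $O(|I|\Lcal)$. So by Cauchy--Schwarz and \eqref{eq:weighted},
\[
\sum_{\phi\in\Fcal(T)}\frac1{|J|}\int_J\max_{I'\subset I}\Bigl|\sum_{n\in I'}\chi_\phi(n,\xi)d_\phi(n)\Bigr|^2d\xi\ll H^2T^2|I|\Lcal^C .
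\]
By Proposition \ref{prop:chi}, the sequence $1/\chi_\phi(n,\xi)$ is bounded and has total variation $O(1)$ on $I$. Partial summation now gives, for each $\xi\in J$,
\[
\max_{I'\subset I}\Bigl|\sum_{n\in I'}d_\phi(n)\Bigr|\ll\max_{I'\subset I}\Bigl|\sum_{n\in I'}\chi_\phi(n,\xi)d_\phi(n)\Bigr| .
\]
The theorem follows on squaring and averaging over $\xi$. \qed

\section{Variance of the Mass in Small Balls}\label{sec:balls}

Let $\phi\in\Fcal(T)$ and $w=gi$. As $\vartheta$ varies, the point $g\bk(\vartheta)\ba(e^\rho)i$ moves at constant speed on the circle of radius $\rho$ about $w$. Expand the unit vector $\pi_\phi(\ba(e^\rho))\phi_0$ as $\sum_nu_n(\rho)\phi_n$. Then
\[
\phi_0(g\bk(\vartheta)\ba(e^\rho))=\sum_{n\in\zz}u_n(\rho)e^{2in\vartheta}\phi_n(g).
\]
For $r>0$, Parseval's identity in $\vartheta$ gives
\begin{equation}\label{eq:polar}
M_\phi(w,r)=\sum_{n\in\zz}p(n)|\phi_n(g)|^2,\qquad p(n):=\frac1{\cosh r-1}\int_0^r|u_n(\rho)|^2\sinh\rho\,d\rho .
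\end{equation}
The weights $p(n)$ depend on $t_\phi$ and $r$, but not on $g$. We prove the following bounds for them in Appendix \ref{app}.

\begin{prop}\label{prop:p}
Let $\phi\in\Fcal(T)$ and $0<r\le1/4$, and put $R=1+Tr$. Then
\[
p(n)\le e^{10Tr-|n|},\qquad p(n)\ll R^{-1},\qquad\sum_{n\in\zz}|p(n+1)-p(n)|^2\ll R^{-3}\Lcal .
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By continuity we may restrict the supremum to $r>0$. For a family of functions $a=(a_\phi(r))$, define the norm
\[
\|a\|_*^2=\sum_{\phi\in\Fcal(T)}\ \sup_{0<r\le1/4}(1+Tr)|a_\phi(r)|^2,
\]
and write $M(w)$ for the family $(M_\phi(w,r))$. Let $X_0$ be the set of points of height at most $T^3$. We first compare two points $w=gi$ and $w'=g'i$ of $X_0$.

Given $r$, let $N$ be the least power of $2$ with $N\ge10Tr+20\Lcal$. Then $N\le10T$ and $N\ll R\Lcal$. The Sobolev inequality on a unit ball about $g$ gives $|\phi_n(g)|^2\ll H(g)(T+|n|)^4$. So by the first bound of Proposition \ref{prop:p}, the terms $|n|>N$ contribute $O(T^{-10})$ to \eqref{eq:polar}. By the other two bounds and Cauchy--Schwarz, the maximum and the total variation of $p$ on $[-N,N]$ are both $O(\Lcal/R)$. Partial summation therefore gives
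\[
R\,|M_\phi(w,r)-M_\phi(w',r)|^2\ll\frac{\Lcal^3}{N}\max_{I'\subset[-N,N]}\Bigl|\sum_{n\in I'}d_\phi(n)\Bigr|^2+T^{-19}.
\]
The right side depends on $r$ only through $N$, which takes $O(\Lcal)$ values. Applying Theorem \ref{thm:types} for each of these values, we find that
\begin{equation}\label{eq:two}
\|M(w)-M(w')\|_*\ll\bigl(H(w)+H(w')\bigr)T\Lcal^C .
\end{equation}

We now average over $w'$. Averaging over balls of radius $r$ is a self-adjoint operator on $L^2(X)$ which fixes constants, so $\int_XM_\phi(w',r)d\nu(w')=1$. If $D>1$, then $X_0=X$. If $D=1$, then $\nu(X\setminus X_0)\ll T^{-3}$, and by self-adjointness
\[
\int_{X\setminus X_0}M_\phi(w',r)d\nu(w')\ll\int_{T^3/2}^\infty\int_0^1|\phi|^2\frac{dxdy}{y^2}\ll T^{-6}\int_{T^3/2}^\infty\int_0^1\Bigl|\frac{\partial\phi}{\partial x}\Bigr|^2dxdy\ll T^{-4}.
\]
Here we used that $\phi$ has zero constant term, and that its Dirichlet energy is $O(T^2)$. In both cases, the mean of $M_\phi(w',r)$ over $w'\in X_0$ is $1+O(T^{-3})$, and $\int_{X_0}H(w')d\nu(w')\ll\Lcal$. By Minkowski's inequality and \eqref{eq:two},
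\[
\|M(w)-1\|_*\ll1+\int_{X_0}\|M(w)-M(w')\|_*\,d\nu(w')\ll H(w)T\Lcal^C .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:planck} and \ref{cor:fourth}]
A form in $\Fcal(T)$ that violates the inequality of Corollary \ref{cor:planck} contributes at least $\frac12\Lcal^{2A}$ to the sum in Theorem \ref{thm:main}. There are thus $O_w(T^2\Lcal^{-A})$ such forms. Corollary \ref{cor:fourth} follows from the case $r=0$, since $|\phi(w)|^4\le2|M_\phi(w,0)-1|^2+2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:many}]
Put $r_0=\frac12T^{-1/(1+s)}\Lcal^{A+5}$ and $\varrho=r_0/\Lcal$. Choose $O(\varrho^{-s})$ points $w_j\in \mathcal Z$ such that every point of $\mathcal Z$ is within $\varrho$ of one of them. By Theorem \ref{thm:main}, the number of $\phi\in\Fcal(T)$ with $|M_\phi(w_j,r)-1|>1/\Lcal$ for some $j$ and some $r\in[r_0/2,1/4]$ is
\[
\ll_{\mathcal Z}\varrho^{-s}\,\frac{T^2\Lcal^{A+2}}{Tr_0}\ll\frac{T^2}{\Lcal}.
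\]
Let $\phi$ be any other form, and let $w\in \mathcal Z$ and $r_0\le r\le1/8$. For a suitable lift of some $w_j$, we have $B_{r-\varrho}(w_j)\subset B_r(w)\subset B_{r+\varrho}(w_j)$. The areas of these three balls agree up to a factor $1+O(1/\Lcal)$, and so $M_\phi(w,r)=1+O(1/\Lcal)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sets}]
By the self-adjointness of ball averaging,
\[
\int_{\Omega_T^-}M_\phi(w,r)d\nu(w)\le\int_{\Omega_T}|\phi|^2d\nu\le\int_{\Omega_T^+}M_\phi(w,r)d\nu(w).
\]
By Cauchy--Schwarz and Theorem \ref{thm:main},
\[
\sum_{\phi\in\Fcal(T)}\Bigl|\frac1{\nu(\Omega_T^\pm)}\int_{\Omega_T^\pm}M_\phi(w,r)d\nu(w)-1\Bigr|^2\ll\frac{T^2}{\Lcal}.
\]
Hence both averages are $1+O(\Lcal^{-1/4})$ for all but $O(T^2\Lcal^{-1/2})$ forms. The corollary follows, since $\nu(\Omega_T^\pm)=(1+o(1))\nu(\Omega_T)$.
\end{proof}

\appendix

\section{Two Archimedean Estimates}\label{app}

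Throughout this appendix $\phi\in\Fcal(T)$, $t=t_\phi$ and $\pi=\pi_\phi$.

\begin{proof}[Proof of Proposition \ref{prop:chi}]
For $\xi\in J$, the quantities $|\sqrt\xi\,h-S|$ and $\sqrt\xi\,|h-1|$ differ by at most $1$. The set $\{h\in G:|h-1|\le s\}$ has Haar measure $\ll s^3$ for all $s>0$, and $\gg s^3$ for $s\le1$. Hence
\begin{equation}\label{eq:moments}
\|f_\xi\|_1\asymp S^{-3},\qquad\int_G|h-1|f_\xi(h)dh\ll S^{-4},\qquad\int_G|\sqrt\xi\,h-S|^2f_\xi(h)dh\ll S^{-3},
\end{equation}
with constants independent of $c_1$. This gives the first claim.

The complexified Lie algebra of $G$ is spanned by the generator of the rotations, which acts on $\phi_n$ by $2in$, and by raising and lowering operators $\mathsf X^\pm$. We normalize these so that $\pi(\mathsf X^\pm)\phi_n$ is a multiple of $\phi_{n\pm1}$ of norm $|\frac12\pm n+it|$. For $|n|\le10T$, it follows that $\|\pi(\mathsf X)\phi_n\|\ll T|\mathsf X|$ for all $\mathsf X$ in the Lie algebra. Therefore
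\[
\|\pi(h)\phi_n-\phi_n\|\ll T|h-1| .
\]
Indeed, near the identity we may write $h=\exp\mathsf X$, and elsewhere the bound is trivial. By \eqref{eq:moments} we get $\chi_\phi(n,\xi)-1\ll T/S=1/c_1$, which gives the second claim.

For real $\mathsf X$, the commutator $[\pi(\mathsf X),\pi(f_\xi)]$ equals $\pi(f')$, where
\[
f'(h)=\frac{d}{ds}\Big|_{s=0}E\bigl(e^{-s\mathsf X}(\sqrt\xi\,h-S)e^{s\mathsf X}\bigr)\ll|\mathsf X|\,|\sqrt\xi\,h-S|^2f_\xi(h).
\]
By \eqref{eq:moments} and linearity, $[\pi(\mathsf X^+),\pi(f_\xi)]$ has operator norm $O(\|f_\xi\|_1)$. On the other hand,
\[
[\pi(\mathsf X^+),\pi(f_\xi)]\phi_n=\|f_\xi\|_1\bigl(\chi_\phi(n,\xi)-\chi_\phi(n+1,\xi)\bigr)\pi(\mathsf X^+)\phi_n,
\]
and $\|\pi(\mathsf X^+)\phi_n\|\ge t>T$. This gives the third claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:p}]
The matrix coefficient of $\phi_0$, at an element that moves $i$ a distance $\delta$, is the spherical function
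\[
P_t(\delta)={}_2F_1\bigl(\tfrac12+it,\tfrac12-it;1;-\sinh^2\tfrac\delta2\bigr)=\frac{\sqrt2}{\pi}\int_0^\delta\frac{\cos tu}{\sqrt{\cosh\delta-\cosh u}}\,du .
\]
Applying this to $\ba(e^{-\rho})\bk(\vartheta)\ba(e^\rho)$ gives
\begin{equation}\label{eq:addition}
\sum_{n\in\zz}|u_n(\rho)|^2e^{2in\vartheta}=P_t(\delta),\qquad\text{where }\sinh\tfrac\delta2=\sinh\rho\,|\sin\vartheta| .
\end{equation}

The $m$th coefficient of the hypergeometric series is at most $\bigl((t+\frac12)_m/m!\bigr)^2$, where $(\cdot)_m$ is the rising factorial. For $|z|<1$, the series is thus bounded by $(1-|z|^{1/2})^{-2t-1}$. We take $z=-\sinh^2\rho\sin^2\vartheta$ with $\rho\le1/4$ and $|\operatorname{Im}\vartheta|\le1/2$. Then $|z|^{1/2}\le\sinh\rho\cosh\frac12\le1-e^{-2\rho}$. So \eqref{eq:addition} extends holomorphically to this strip, where it is bounded by $e^{10T\rho}$. Shifting the contour in the formula for its Fourier coefficients gives $|u_n(\rho)|^2\le e^{10T\rho-|n|}$, and the first claim follows.

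For the other two claims, we use the familiar bound
\begin{equation}\label{eq:ball}
\int_0^{\delta_1}P_t(\delta)\sinh\delta\,d\delta=\frac{\sqrt2}{\pi t}\int_0^{\delta_1}\frac{\sinh u\,\sin tu}{\sqrt{\cosh\delta_1-\cosh u}}\,du\ll t^{-3/2}\delta_1^{1/2}\qquad(0<\delta_1\le1).
\end{equation}
The identity comes from interchanging the integrals and integrating by parts. For the bound, note that the factor multiplying $\sin tu$ is increasing and is $O(\sqrt{\delta_1/(\delta_1-u)})$. We estimate the range $u>\delta_1-1/t$ trivially, and the rest by the second mean value theorem.

Let $\widehat p(\vartheta)=\sum_np(n)e^{2in\vartheta}$ and $s=|\sin\vartheta|>0$. In \eqref{eq:addition} we have $\sinh\delta\,d\delta=4s^2\sinh\rho\cosh\rho\,d\rho$, and so
\[
\widehat p(\vartheta)=\frac1{4s^2(\cosh r-1)}\int_0^{\delta_r}P_t(\delta)\frac{\sinh\delta}{\cosh\rho}\,d\delta,
\]
where $\delta_r\le2s\sinh r$ is the value of $\delta$ at $\rho=r$. The factor $1/\cosh\rho$ is positive and decreasing in $\delta$. By the second mean value theorem and \eqref{eq:ball}, we get $\widehat p(\vartheta)\ll(trs)^{-3/2}$. Since $p$ is nonnegative and sums to $1$, we also have $|\widehat p|\le1$. Hence
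\[
\widehat p(\vartheta)\ll(1+R|\sin\vartheta|)^{-3/2}.
\]
Integrating over $\vartheta$ gives $p(n)\ll1/R$. Finally, by Parseval's identity,
\[
\sum_{n\in\zz}|p(n+1)-p(n)|^2=\frac4\pi\int_0^\pi\sin^2\vartheta\,|\widehat p(\vartheta)|^2d\vartheta\ll R^{-3}\log(2R)\ll R^{-3}\Lcal .\qedhere
\]
\end{proof}

\end{document}
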